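\documentclass[oneside]{amsart}
\usepackage{geometry,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\epsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\gtop}{g_4^{\mathrm{top}}}
\newcommand{\ctop}{c_4^{\mathrm{top}}}

\begin{document}

\title{The Concordance Knot Graph and the Slice Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the slice genus of a knot with its four-dimensional clasp number, which bounds from below the distance to the unknot in the concordance knot graph. We prove that knots of smooth slice genus one have unbounded clasp number, even in the topological category. With the same knots we disprove the conjecture of Feller, Miller and Pinz\'on-Caicedo that the topological slice genus of a satellite $P(K)$ is at most the sum of those of $P(U)$ and $K$. The inequality fails by an arbitrarily large amount, for patterns of winding number one.
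\end{abstract}

\maketitle

\section{Introduction}\label{SecIntro}

The failure of a knot $K$ to be slice can be measured by handles or by double points. The slice genus $g_4(K)$ is the least genus of a smooth oriented surface in $B^4$ with boundary $K$. The four-dimensional clasp number $c_4(K)$ is the least number of transverse double points of a smoothly immersed disk in $B^4$ with boundary $K$. Using locally flat surfaces instead gives $\gtop\le g_4$ and $\ctop\le c_4$. A double point can be traded for a handle, so $g_4\le c_4$ and $\gtop\le\ctop$. Our first result is that there is no bound of any kind in the other direction.

\begin{theorem}\label{Main1}
For every $n$ there is a knot $K$ with $g_4(K)=1$ and $\ctop(K)>n$.
\end{theorem}

Since the upper bound is smooth and the lower bound is topological, the theorem settles the matter in both categories. The knots that prove it also behave unexpectedly under satellite operations. Feller, Miller and Pinz\'on-Caicedo \cite{FMP} conjectured that
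\begin{equation}\label{EqConj}
\gtop(P(K))\le \gtop(P(U))+\gtop(K)
\end{equation}
for every pattern $P$ and every knot $K$, where $U$ is the unknot. We show that this is false.

\begin{theorem}\label{Main2}
For every $n$ there are a knot $K$ with $g_4(K)=1$ and a pattern $P$ of winding number one, such that $P(U)$ is ribbon and $\gtop(P(K))>n$.
\end{theorem}

The clasp number goes back to Shibuya \cite{Shibuya}, and knots with $c_4>g_4$ appear in the work of Murakami--Yasuhara \cite{MY} and Owens--Strle \cite{OS}. Following a question of Kronheimer and Mrowka \cite{KM}, the difference $c_4-g_4$ was shown to be unbounded by Juh\'asz--Zemke \cite{JZ} and by Daemi--Scaduto \cite{DS}, and Feller--Park \cite{FP} did the same in the topological category. The families in \cite{DS} and \cite{FP} have genus $n$ and clasp number at least $2n$. To our knowledge it was open, in either category, whether the ratio of the two invariants is bounded. As for \eqref{EqConj}, it fails for cables in the smooth category. In the topological category it is proved in \cite{FMP} with the $\Z$-slice genus in place of $\gtop$, and it is shown there that the Tristram--Levine and Casson--Gordon genus bounds cannot disprove it.

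Theorem \ref{Main1} has a consequence for the knot graphs of Jabuka, Liu and Moore \cite{JLM}. Their concordance knot graph $\mathcal{CK}_\times$ has a vertex for each smooth concordance class, and an edge whenever two classes have representatives that differ by a crossing change. The same set of classes carries the metric $d_g([K],[K'])=g_4(K\#-K')$ studied by Cochran and Harvey \cite{CH}.

\begin{corollary}\label{Main3}
The closed unit ball of $d_g$ has infinite diameter in $\mathcal{CK}_\times$. In particular, the identity map is not a quasi-isometry between the two metrics.
\end{corollary}

Part of our argument resembles the method by which distances are estimated in \cite{JLM}, building on \cite{HNT}. One takes a connected sum of many small torus knots, so that the homology of a branched cover has many independent generators, and one shows that each move accounts for only a bounded number of them. We carry out such a count for sums of trefoils, with dihedral covers and in dimension four. The count alone does not tell handles from double points, so we apply it to the rank of a bilinear form on the generators. The distinction then comes from a simple fact. If $t$ denotes the action of a meridian, a tube imposes a relation of the form $(t-1)x=0$, whereas a double point imposes only $(t-1)^2x=0$.

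Several other ingredients are borrowed. Extending characters of a branched cover across a surface exterior is due to Casson--Gordon \cite{CG} and Gilmer \cite{Gilmer}. Infecting by knots of very large signature to force curves to die in solvable quotients comes from \cite{COT,CT,CHL}. Cha, Miller and Powell \cite{CMP} first combined a count in metabelian twisted homology with amenable signatures to bound the slice genus. Our bilinear form is a kind of triple linking number, and triple linking numbers were used by Park and Powell \cite{PP} to obstruct homotopy ribbon disks. We are able to treat arbitrary surfaces because of Lemma \ref{LemAcyclic}, which supplies a character for which the exterior looks homologically like that of a ribbon surface.

\subsection{Organization}
Section \ref{SecBackground} collects what we need about surface exteriors, infection, cocycles and $\rho$-invariants, and proves the lemma on characters. Section \ref{SecKnots} computes a bilinear form on connected sums of trefoils and constructs the knots and patterns. Section \ref{SecReps} determines how many of their representations extend over the exterior of a surface of bounded complexity. In Section \ref{SecProofs} we restate Theorems \ref{Main1} and \ref{Main2} for these specific knots and prove them.

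\section{Background Material}\label{SecBackground}

Sections \ref{SubExteriors}--\ref{SubRho} recall standard facts and fix notation, and Section \ref{SubAcyclic} contains an elementary lemma for which we know no reference. We write $E(L)$ for the exterior of a knot $L$ and $[g,h]=ghg^{-1}h^{-1}$. Unless other coefficients are named, modules are finite-dimensional complex representations.

\subsection{Surface exteriors}\label{SubExteriors}
Let $F\subset B^4$ be a locally flat surface bounded by a knot $L$, of one of two types:
\begin{itemize}
\item[(D)] an immersed disk with $b$ transverse double points;
\item[(S)] an embedded connected oriented surface of genus $b/2$.
\end{itemize}
Then $F$ has a regular neighborhood \cite[Section 9.3]{FQ}. Let $X$ be the closure of its complement, and put $E=E(L)$ and $\pi=\pi_1(X)$. The pair $(X,E)$ has the homotopy type of a finite CW pair, and $X$ satisfies Poincar\'e duality with twisted coefficients; see \cite{FNOP}.

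We have $\partial X=E\cup N$, glued along a torus. In type (S), $N=F\times S^1$. In type (D), $N$ is obtained from $(\text{disk with $2b$ holes})\times S^1$ by gluing $2b$ boundary tori in pairs, in a way determined by the signs of the double points. The meridian of $L$ is glued to the circle factor, and the longitude to the slope that is null-homologous in $N$. Thus for each $b$ there are only finitely many possibilities for $N$ and its gluing.

We place the base point on $\partial E$, and write $\mu_0$ for the meridian of $L$ and $\eps\colon\pi\to\Z$ for the linking number. By Alexander duality,
\[
H_1(X)=\Z,\qquad H_2(X)=\Z^b,\qquad H_3(X)=0,
\]
so that $X$ has Euler characteristic $b$. The group $H_2(X)$ has a basis of tori $T_1,\dots,T_b$. In type (D) these are the Clifford tori of the double points, and in type (S) they are the circle bundles over a basis of curves on $F$. Hence there are elements $w_1,\dots,w_b\in\pi$ such that, up to conjugation, the two generators of $\pi_1(T_i)$ map to
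\begin{equation}\label{EqTori}
\mu_0 \text{ and } w_i\mu_0w_i^{-1} \quad\text{in type (D)},\qquad\qquad \mu_0 \text{ and } w_i\quad\text{in type (S)}.
\end{equation}

\subsection{Infection}\label{SubInfection}
To \emph{infect} an oriented $3$-manifold $Y_0$ by a knot $J$ along a framed curve $\eta$, one replaces a tubular neighborhood of $\eta$ by $E(J)$. The meridian of $J$ is glued to the longitude of $\eta$, and the longitude of $J$ to the meridian of $\eta$. The result $Y$ has a degree one \emph{collapse map} to $Y_0$. On fundamental groups this map is onto, and its kernel is normally generated by the commutator subgroup of $\pi_1E(J)$.

Infecting a knot exterior along a $0$-framed unlink gives another knot exterior. The Alexander module is unchanged if the curves have linking number zero with the knot. A \emph{crossing circle} for a knot is the boundary of an embedded disk that meets the knot transversely in two points of opposite sign.

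\begin{lemma}\label{LemGenusOne}
If $K$ is obtained from $K'$ by infection along a crossing circle, then $K$ and $K'$ cobound a smooth oriented cobordism of genus one.
\end{lemma}

\begin{proof}
Perform an oriented band move on $K'$ along an arc in the disk joining the two points. The resulting link misses the disk, so infection along the circle does not change it. Thus $K$ and $K'$ are each one oriented band move from the same link.
\end{proof}

Given a ribbon disk for a knot $R$, presented by disks and bands, we call the small crossing circles around its bands the \emph{band circles}. The exterior of the ribbon disk is built from $E(R)\times[0,1]$ by attaching $2$-handles along the band circles, and then $3$-handles. So its fundamental group is the quotient of $\pi_1E(R)$ by the band circles. Infection along the band circles ties knots in the bands, and produces another ribbon knot.

\subsection{Cocycles}\label{SubCocycles}
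Let $\Pi$ be a finitely generated group and $M$ a $\Pi$-module of dimension $m$. We write $Z^1(\Pi;M)$ for the space of cocycles, that is, of maps $x\colon\Pi\to M$ with $x(gh)=x(g)+g\,x(h)$, and $z(\Pi;M)$ for its dimension. Then
\[
z(\Pi;M)-m\le\dim H^1(\Pi;M)\le z(\Pi;M).
\]
The number $z$ is additive under free products. Adding a relation that acts trivially on $M$ lowers it by an amount between $0$ and $m$. If $W'\subset W$ are connected spaces, then $H^1(W,W';M)$ is the space of cocycles on $\pi_1W$ that vanish on $\pi_1W'$.

For representations $\Phi_1$ on $M_1$ and $\Phi_2$ on $M_2$, the formula
\[
g\mapsto\begin{pmatrix}\Phi_1(g)&\xi(g)\Phi_2(g)\\0&\Phi_2(g)\end{pmatrix}
\]
defines a representation exactly when $\xi\in Z^1(\Pi;\Hom(M_2,M_1))$. We call it the \emph{extension given by $\xi$}. In particular, with $\Phi_1$ and $\Phi_2$ fixed, the possible upper right blocks form a vector space.

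\subsection{Von Neumann $\rho$-invariants}\label{SubRho}
A closed oriented $3$-manifold $Y$ and a homomorphism $\phi\colon\pi_1Y\to\Gamma$ determine a real number $\rho^{(2)}(Y,\phi)$. We use three of its properties; \cite[Section 4]{CMP} gives an overview.
\begin{itemize}
\item[(R1)] For each $Y$ there is a constant $C_Y$ such that $|\rho^{(2)}(Y,\phi)|\le C_Y$ for all $\Gamma$ and $\phi$ \cite{ChG}.
\item[(R2)] Let $p$ be a prime. Suppose that $\Gamma$ has a finite subnormal series whose quotients are abelian and have no torsion prime to $p$. If $Y$ bounds a compact oriented topological $4$-manifold $X$ over which $\phi$ extends, then $|\rho^{(2)}(Y,\phi)|\le2\dim H_2(X;\Z/p)$. Indeed, $\Gamma$ is amenable and lies in Strebel's class $D(\Z/p)$ \cite[Lemma 6.8]{CO}, so the second $L^2$-Betti number of $X$ is at most $\dim H_2(X;\Z/p)$ \cite[Theorem 3.11]{Cha}.
\item[(R3)] Suppose that $Y$ is obtained from $Y_0$ by infection by $J$ along disjoint curves $\eta_i$, and that $\phi$ is the composition of the collapse map with $\phi_0\colon\pi_1Y_0\to\Gamma$. Then, up to an overall sign convention,
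\[
\rho^{(2)}(Y,\phi)-\rho^{(2)}(Y_0,\phi_0)=\sum_i\overline\sigma_J(o_i).
\]
Here $o_i$ is the order of $\phi_0(\eta_i)$, and $\overline\sigma_J(o)$ is the average of the Tristram--Levine signature of $J$ over the $o$-th roots of unity, or over the circle if $o=\infty$. See \cite{COT,CHL,CO}.
\end{itemize}
Let $J$ be the connected sum of $s$ copies of one trefoil. Its signature function is $\pm2s$ on the open arc from $e^{\pi i/3}$ to $e^{5\pi i/3}$, and is zero off the closed arc. Hence $\overline\sigma_J(1)=0$, and with a fixed sign,
\begin{equation}\label{EqAverage}
\overline\sigma_J(o)=\pm\tfrac43s\qquad\text{for } o=3,9,27,\dots\text{ and for }o=\infty.
\end{equation}

\subsection{Acyclic characters}\label{SubAcyclic}

\begin{lemma}\label{LemAcyclic}
Let $(W,W')$ be a finite CW pair of nonempty connected complexes such that $H=H_1(W,W';\Z)$ is finite, and let $p$ be a prime. For every character $\chi\colon H_1(W)\to\C^*$ of $p$-power order, there is a character $\theta$ of $H$ of $p$-power order such that $H_1(W,W';\C_{\chi\theta})=0$.
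\end{lemma}

Here $H$ is viewed as a quotient of $H_1(W)$, so $\chi\theta$ and $\chi$ agree on $W'$.

\begin{proof}
We may assume that all $0$-cells lie in $W'$. Let $m$ be the number of $1$-cells outside $W'$. Let $\mathcal I\subset\Z[H_1(W)]$ be the ideal of $m\times m$ minors of the relative boundary map from $2$-cells to $1$-cells. For a character $\psi$, we have $H_1(W,W';\C_\psi)=0$ if and only if $\psi(\mathcal I)\ne0$. The augmented matrix presents $H$, so there is $\delta\in\mathcal I$ with augmentation $|H|$.

Let $Q$ be the largest quotient of $H$ that is a $p$-group, and let $\delta_0$ be the sum of those terms of $\delta$ whose group elements die in $Q$. For every character $\psi$,
\begin{equation}\label{EqSum}
\sum_{\theta\in\Hom(Q,\C^*)}(\psi\theta)(\delta)=|Q|\,\psi(\delta_0).
\end{equation}
If $\theta\ne1$, then $H_0(W;\C_\theta)=0$ and $H_0(W';\C_\theta)=\C$. So $H_1(W,W';\C_\theta)\ne0$, and $\theta(\delta)=0$. Taking $\psi=1$ in \eqref{EqSum}, we see that $\delta_0$ has augmentation $|H|/|Q|$, which is prime to $p$.

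The values of $\chi$ lie in $\Z[\zeta]$, for a root of unity $\zeta\neq1$ of $p$-power order. Under the map $\Z[\zeta]\to\Z/p$ sending $\zeta$ to $1$, the element $\chi(\delta_0)$ goes to the augmentation of $\delta_0$. Thus $\chi(\delta_0)\ne0$, and \eqref{EqSum} with $\psi=\chi$ gives a $\theta$ with $(\chi\theta)(\delta)\ne0$.
\end{proof}

\section{Knots Built from Trefoils}\label{SecKnots}

Here we define an element $a$ in the group of a connected sum of trefoils, and show that a form of large rank is attached to it (Section \ref{SubForm}). We then use $a$ to construct our examples (Section \ref{SubConstruction}).

\subsection{A bilinear form}\label{SubForm}
Let $S_k$ be the connected sum of $3k$ trefoils. Its group is
\[
G_k=\langle\,\mu,\nu_1,\dots,\nu_{3k}\mid\mu\nu_v\mu=\nu_v\mu\nu_v\ \text{ for all }v\,\rangle,
\]
with meridian $\mu$ and abelianization map $\eps$. Put $r_v=\nu_v\mu^{-1}$ and
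\[
p_i=[r_{3i-2},r_{3i-1}],\qquad q_i=[r_{3i-1},r_{3i}],\qquad a=[p_1,q_1]\cdots[p_k,q_k].
\]

Let $\rho\colon G_k\to O(2)$ be a homomorphism for which $A=\rho(\mu)$ is a reflection. Then $Q_v=\rho(r_v)$ is a rotation with $Q_v^3=1$, and we call the index $v$ \emph{colored} if $Q_v\ne1$. Let $V=\C^2$ be the corresponding module, identified with its dual by the standard symmetric bilinear form. Since $p_i$ and $q_i$ lie in $\ker\rho$, we have $\rho(a)=1$, and every cocycle with values in $V$ vanishes on $a$.

Let $Z_k\subset Z^1(G_k;V)$ be the space of cocycles vanishing on $\mu$, and define
\[
\Omega(y,x)=\sum_{i=1}^k\big(y(p_i)\cdot x(q_i)-y(q_i)\cdot x(p_i)\big),\qquad x,y\in Z_k.
\]
Let $\Lambda=\C[t]/(t-1)^2$, with $g$ acting as $t^{\eps(g)}$. A cocycle $\xi$ with values in $\Hom(V,\Lambda)=\Lambda\otimes V$ has a \emph{reduction} $\overline\xi$ with values in $V$, obtained by setting $t=1$.

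\begin{lemma}\label{LemForm}
Suppose that at most $f$ indices are not colored.
\begin{itemize}
\item[(i)] Every element of $Z_k$ is the reduction of a cocycle in $Z^1(G_k;\Lambda\otimes V)$ that vanishes on $\mu$.
\item[(ii)] The form $\Omega$ has rank at least $2(k-f)$.
\end{itemize}
\end{lemma}

\begin{proof}
A cocycle vanishing on $\mu$, with values in any module, amounts to an independent choice for each $v$ of a vector $x(\nu_v)=x(r_v)$ in the kernel of $1-\mu+\nu_v\mu$. On $\Lambda\otimes V$ this operator is $1-tA+t^2Q_v$.

(i) If $v$ is not colored, the operator at $t=1$ is $2-A$, which is invertible. If $v$ is colored, then in a suitable eigenbasis for $Q_v$ it is
\[
\begin{pmatrix}1+t^2\zeta&-t\\-t&1+t^2\zeta^{-1}\end{pmatrix},\qquad\zeta=e^{2\pi i/3}.
\]
The determinant is $(1-t^2)^2$, which is zero in $\Lambda$. So the vector $(t,1+t^2\zeta)$ lies in the kernel. Its reduction spans the kernel at $t=1$, which is one-dimensional.

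(ii) Let $e$ be a real unit vector fixed by $A$. For colored $v$, the nonzero vector $(Q_v-1)e$ lies in the kernel of $1-A+Q_v$. Thus the elements of $Z_k$ are given by $x(r_v)=\alpha_v(Q_v-1)e$, with one free coordinate $\alpha_v$ for each colored index. Since rotations commute,
\[
x([r_v,r_w])=(1-Q_w)x(r_v)+(Q_v-1)x(r_w)=(\alpha_w-\alpha_v)\,e_{vw},\qquad e_{vw}=(Q_v-1)(Q_w-1)e .
\]
If $v$ and $w$ are colored, then $e_{vw}$ is $-3Q_ve$ or $3e$. The angle between two such vectors is a multiple of $\pi/3$, so they are never orthogonal.

The $k$ summands of $\Omega$ involve disjoint triples of indices, and at least $k-f$ of these triples are entirely colored. Number the indices of such a triple $1,2,3$, and let $\alpha'_v$ be the coordinates of $y$. The corresponding summand is
\[
(e_{12}\cdot e_{23})\big((\alpha'_2-\alpha'_1)(\alpha_3-\alpha_2)-(\alpha'_3-\alpha'_2)(\alpha_2-\alpha_1)\big),
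\]
which has rank two.
\end{proof}

The next lemma explains the role of $\Omega$. Let $\mathcal A$ be either $\Lambda$ or the trivial module $\C=\Lambda/(t-1)$, and consider representations on $\mathcal A\oplus V\oplus\C$ of the form
\begin{equation}\label{EqTriangular}
\Phi(g)=\begin{pmatrix}t^{\eps(g)}&\xi(g)\rho(g)&\omega(g)\\0&\rho(g)&x(g)\\0&0&1\end{pmatrix}.
\end{equation}
Here $\xi$ and $x$ are cocycles with values in $\mathcal A\otimes V$ and in $V$. We call $\omega(g)\in\mathcal A$ the \emph{corner}.

\begin{lemma}\label{LemCorner}
Let $\Phi$ be a representation of $G_k$ of the form \eqref{EqTriangular}, with $\xi(\mu)=0$ and $x(\mu)=0$. Then $\Phi(a)$ differs from the identity only in its corner, and $\omega(a)\equiv\Omega(\overline\xi,x)$ modulo $t-1$. If $\mathcal A=\Lambda$ and $\Omega(\overline\xi,x)\ne0$, then $\Phi([\mu,a])\ne1$.
\end{lemma}

\begin{proof}
The diagonal blocks of $\Phi(p_i)$ and $\Phi(q_i)$ are identities. So their commutator differs from the identity only in its corner, which is $\xi(p_i)x(q_i)-\xi(q_i)x(p_i)$. Summing over $i$ gives the first claim. Conjugation by $\Phi(\mu)$ multiplies the corner of $\Phi(a)$ by $t$. Hence $\Phi([\mu,a])$ has corner $(t-1)\,\Omega(\overline\xi,x)$.
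\end{proof}

\subsection{The knots and the patterns}\label{SubConstruction}
Let $R=S_k\#-S_k$. Its group is $G_k*_{\langle\mu\rangle}G_k$. The standard ribbon disk for $R$ has group $G_k$, and the inclusion induces the folding map $G_k*_{\langle\mu\rangle}G_k\to G_k$. Fix a presentation of this disk by disks and bands, and let $\beta$ be the set of its band circles.

Take two small meridional disks of $R$ with opposite orientations, and join them by a thin band that follows a loop folding to $a$. We keep this band away from $R$ and from the disks bounded by $\beta$. The boundary $\eta$ of the resulting disk is a crossing circle whose class folds to $[\mu,a]$, and $\beta\cup\eta$ is an unlink.

Next, let $R'$ be a second copy of $R$, with $G_k'$, $\mu'$, $a'$ and $\beta'$ as above. Choose a curve $\gamma$ in $E(R')$ whose class folds to $\mu'a'$, and which misses the small disks bounded by $\beta'$. After changing crossings of $\gamma$ with itself, we may assume that it is unknotted. Then $\beta'\cup\gamma$ is an unlink.

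\begin{definition}\label{DefKnots}
Let $J$ be the connected sum of $s$ copies of one trefoil.
\begin{itemize}
\item[(i)] The knot $K=K(k,s)$ is obtained from $R$ by infection by $J$ along every component of $\beta\cup\eta$.
\item[(ii)] The pattern $P=P(k,s)$ is obtained from $R'$ by infection by $J$ along every component of $\beta'$. It is regarded as a knot in the solid torus $E(\gamma)$.
\end{itemize}
\end{definition}

\begin{proposition}\label{PropUpper}
We have $g_4(K)\le1$. The pattern $P$ has winding number one, and $P(U)$ is ribbon.
\end{proposition}

\begin{proof}
Infection along band circles preserves ribbon knots, and $\eta$ is still a crossing circle after the infection along $\beta$. Now apply Lemma \ref{LemGenusOne}. The winding number of $P$ is $\eps(\mu'a')=1$.
\end{proof}

We shall study immersed disks bounded by $K$ and embedded surfaces bounded by $P(K)$ at the same time, with the following notation.
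\[
\begin{array}{c|c|c|c|c|c}
\text{type}&L&L_0&\text{marked curves}&G&\mu_0\\\hline
\text{(D)}&K&R&\beta,\ \eta&G_k&\mu\\
\text{(S)}&P(K)&R'\text{ infected by $R$ along }\gamma&\beta',\ \beta,\ \eta&G_k'*_{\mu'a'=\mu}G_k&\mu'
\end{array}
\]
In both types $E(L)$ is obtained from $E(L_0)$ by infection by $J$ along the marked curves. These curves are null-homologous, and neither they nor $L_0$ depend on $s$.

The group $G$ is the quotient of $\pi_1E(L_0)$ by all the band circles. To see this in type (S), note that killing $\beta$ kills the longitude of $R$, which is the meridian of $\gamma$. In both types $G$ is generated by $\mu_0$ and the elements $r_v$ of its one or two copies of $G_k$. Let $n$ be the number of these elements, so that $n=3k$ or $n=6k$.

\begin{lemma}\label{LemDouble}
The Alexander module of $L$ is $(\Z[t^{\pm1}]/(t^2-t+1))^{2n}$. For every $G$-module $M$ of dimension $m$,
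\[
z(\pi_1E(L);M)\ge2z(G;M)-4m.
\]
\end{lemma}

\begin{proof}
The knots $L$ and $L_0$ have the same Alexander module. In type (S) it is the direct sum of the modules of $R'$ and $R$, because the winding number is one \cite{LM}. This gives the first claim.

The collapse map is onto on fundamental groups, so it suffices to prove the inequality for $L_0$. In type (D), $\pi_1E(L_0)$ is obtained from $G*G$ by adding one relation. In type (S), the quotient of $\pi_1E(L_0)$ by the longitude of $R$ is obtained from $G_k'*G_k'*G_k*G_k$ by adding four relations. Two of them identify meridians, one identifies $\gamma$ with $\mu$, and one kills the longitude. Since $z(G;M)\le z(G_k';M)+z(G_k;M)$, the claim follows from Section \ref{SubCocycles}.
\end{proof}

\section{Representations of Surface Exteriors}\label{SecReps}

Fix an integer $b_0\ge0$, and set
\begin{equation}\label{EqParameters}
\kappa=2b_0+7,\qquad k=400\kappa^3.
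\end{equation}
As the type varies and $b$ ranges up to $b_0$, there are only finitely many closed manifolds $Y_0=E(L_0)\cup N$. Let $C$ be a constant as in (R1) that serves for all of them, and choose $s$ so that
\begin{equation}\label{EqS}
\tfrac43s>C+2b_0.
\end{equation}
Throughout this section we suppose that $L$ bounds a surface $F$ of the corresponding type with $b\le b_0$, and we use the notation of Section \ref{SubExteriors}. We show that suitable representations of $\pi$ restrict to representations of $G$ (Section \ref{SubForcing}). We then show that, conversely, most cocycles on $G$ extend to $\pi$ (Sections \ref{SubDihedral} and \ref{SubExtension}).

\subsection{The marked curves die}\label{SubForcing}
A representation $\Phi$ of $\pi$ is \emph{admissible} if $\Phi(\ker\eps)$ has a normal unipotent subgroup whose quotient is a cyclic $3$-group.

\begin{proposition}\label{PropForcing}
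If $\Phi$ is admissible, then its restriction to $\pi_1E$ factors through $G$, and $\Phi([\mu,a])=1$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the image of $\phi=(\eps,\Phi)$. Unipotent complex matrix groups are torsion-free and nilpotent. So $\Gamma$ satisfies the hypothesis of (R2) with $p=3$, and each of its elements has infinite order or order a power of $3$.

We first show that $\phi$ kills the commutator subgroup of each copy of $\pi_1E(J)$. The marked curves are null-homologous, so $\pi_1E(J)$ maps into $\ker\eps$. The preimage of the unipotent subgroup is then the fundamental group of a cyclic cover of $E(J)$ whose degree is a power of $3$. Such a cover has first Betti number one. A finitely generated torsion-free nilpotent group with first Betti number at most one is cyclic. So on the group of the cover, $\phi$ is a map to $\Z$. This map must be proportional to the linking number with $J$, and therefore it kills the commutator subgroup of $\pi_1E(J)$.

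It follows that the restriction of $\phi$ to $\pi_1(\partial X)$ factors through some $\phi_0\colon\pi_1Y_0\to\Gamma$. Suppose that $\phi_0$ is nontrivial on exactly $j$ marked curves. By (R1)--(R3) and \eqref{EqAverage},
\[
\tfrac43sj\le|\rho^{(2)}(\partial X,\phi)|+|\rho^{(2)}(Y_0,\phi_0)|\le2b+C.
\]
By \eqref{EqS} we have $j=0$. Thus all the band circles die, and so does $\eta$.
\end{proof}

\subsection{A dihedral representation}\label{SubDihedral}
Let $\widetilde E\subset\widetilde X$ be the double covers. Let $\mathcal R$ be the ring $\Z_{(3)}$, with $g\in\pi$ acting as $(-1)^{\eps(g)}$. Then
\[
H_1(\widetilde X;\Z_{(3)})=H_1(X;\Z_{(3)})\oplus H_1(X;\mathcal R).
\]
With the sign action on $\Z$ we have $H_0(X;\Z)=\Z/2$. Comparing with $H_*(X;\Z/2)$ by the universal coefficient theorem, we find that $H_1(X;\mathcal R)$ is finite and that $H_2(X;\mathcal R)$ has rank at most $b$.

Fix a reflection $A\in O(2)$. A character $\chi$ of $H_1(X;\mathcal R)$, extended trivially over the other summand, is a character of $\pi_1\widetilde X$. It induces a representation $\rho_\chi\colon\pi\to O(2)$ with $\rho_\chi(\mu_0)=A$, which sends $g\in\ker\eps$ to the rotation $\chi(g)$. This representation is admissible, so it restricts to a representation of $G$.

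\begin{proposition}\label{PropDihedral}
There is a character $\chi$ such that $H^1(X,E;\rho_\chi)=0$ and $\rho_\chi(r_v)\ne1$ for all but at most $b/2$ of the $n$ elements $r_v$.
\end{proposition}

\begin{proof}
In this paragraph the coefficients are $\mathcal R$. The circle factor of $N$ acts by $-1$, and $2$ is invertible in $\mathcal R$. So $N$ and its boundary are acyclic, and Lemma \ref{LemDouble} gives
\[
H_1(\partial X)=H_1(E)=(\Z/3)^{2n}.
\]
Let $I$ be the image of this group in $H_1(X)$. By duality, the kernel of $H_1(\partial X)\to I$ is isomorphic to the image of $H^2(X)\to H^2(\partial X)$. The group $H^2(X)$ is generated by $\Ext(H_1(X),\mathcal R)$ and at most $b$ further elements. On the Ext term, the restriction map factors through $\Ext(I,\mathcal R)\cong I$. Hence $2n-\dim I\le\dim I+b$, that is, $\dim I\ge n-b/2$.

Every character of $I$ extends to a character $\chi$ of $H_1(X;\mathcal R)$. By Proposition \ref{PropForcing}, it is determined by the values $\chi(r_v)$. So the characters of $I$ form a subspace of $(\Z/3)^n$ of dimension at least $n-b/2$. By Gaussian elimination, this subspace contains a vector with at least $n-b/2$ nonzero coordinates. Choose a corresponding $\chi$.

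Since $H_1(X,E;\Z)=0$, the group $H_1(\widetilde X,\widetilde E;\Z)$ is finite, and its $3$-primary part is $H_1(X;\mathcal R)/I$. By Lemma \ref{LemAcyclic} we can multiply $\chi$ by a character of this quotient so that $H_1(\widetilde X,\widetilde E;\C_\chi)=0$. This does not change the values $\chi(r_v)$. By Shapiro's lemma $H_1(X,E;\rho_\chi)=0$, and since $\rho_\chi$ is self-dual, $H^1(X,E;\rho_\chi)=0$.
\end{proof}

Fix such a $\chi$. Write $\rho=\rho_\chi$, and let $V$ and $V_2$ be the modules of $\rho_\chi$ and $\rho_{\chi^2}$. In type (S) we have $\rho(\mu)=\rho(\mu'a')=A$. So in either type Lemma \ref{LemForm} applies to each copy of $G_k$ in $G$, and gives
\begin{equation}\label{EqRank}
\operatorname{rank}\Omega\ge2k-b_0.
\end{equation}

\subsection{Extending cocycles}\label{SubExtension}
A $\pi$-module is \emph{good} if it has a filtration whose quotients are among the trivial module $\C$, the sign module $\C_-$, $V$ and $V_2$. Duals and extensions of good modules are good, and so is $V\otimes V=\C\oplus\C_-\oplus V_2$.

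The group $\ker\eps\cap\ker\rho$ acts unipotently on a good module. So good modules are admissible, and Proposition \ref{PropForcing} makes them $G$-modules. A cocycle on $\pi$ with values in a good module gives an extension which is again good. Hence it restricts to a cocycle on $G$.

Let $Z_0(G;M)$ be the space of cocycles on $G$ that vanish on $\mu_0$. We call such a cocycle \emph{extendable} if it is the restriction of a cocycle on $\pi$ that vanishes on $w_1,\dots,w_b$. The following count is the four-dimensional version of the estimates in \cite{HNT,JLM}.

\begin{proposition}\label{PropExtension}
Let $M$ be a good module of dimension $m$.
\begin{itemize}
\item[(i)] The restriction map $Z^1(\pi;M)\to Z^1(G;M)$ is injective.
\item[(ii)] The extendable cocycles form a subspace of codimension at most $\kappa m$ in $Z_0(G;M)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) The group $H^1(X,E;-)$ vanishes for $\C$ and $\C_-$, because $H_1(\widetilde X,\widetilde E;\Z)$ is finite. It vanishes for $V$ by Proposition \ref{PropDihedral}. It vanishes for $V_2$ because $\chi$ has odd order, so that $\chi^2$ is a Galois conjugate of $\chi$. By induction along the filtration, $H^1(X,E;M)=0$. This is the assertion.

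(ii) Write $h^i$ for $\dim H^i$. A cocycle on $\pi_1E$ that vanishes on the meridian and the longitude extends by zero over $\pi_1N$. Together with Lemma \ref{LemDouble}, this gives
\[
h^1(\partial X;M)\ge z(\pi_1\partial X;M)-m\ge z(\pi_1E;M)-3m\ge2z(G;M)-7m.
\]
On the other hand, $H^1(X,\partial X;M)$ is a subspace of $H^1(X,E;M)=0$. So $h^3(X;M^*)=0$ by duality. Since $X$ has Euler characteristic $b$, it follows that $h^2(X;M^*)\le h^1(X;M^*)+bm$. The exact sequence of the pair and duality now give
\begin{align*}
h^1(\partial X;M)&\le h^1(X;M)+h^2(X,\partial X;M)=h^1(X;M)+h^2(X;M^*)\\
&\le z(\pi;M)+z(\pi;M^*)+bm.
\end{align*}
Put $\Delta(M)=z(G;M)-z(\pi;M)$, which is nonnegative by (i). Combine the two estimates, and add the resulting inequality to the same inequality for $M^*$. We obtain
\[
\Delta(M)+\Delta(M^*)\le(b+7)m.
\]
Thus the cocycles that extend to $\pi$ have codimension at most $(b+7)m$. Vanishing on $w_1,\dots,w_b$ imposes at most $bm$ further linear conditions, and $2b+7\le\kappa$.
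\end{proof}

By part (i) an extendable cocycle has only one extension to $\pi$, which we denote by the same letter.

\subsection{Central lifts}\label{SubLifts}
The next lemma is where double points and handles differ.

\begin{lemma}\label{LemLift}
Let $\mathcal Z\cong\C$ be a central subgroup of a group $\mathcal G$. Let $\Psi\colon\pi\to\mathcal G/\mathcal Z$ be a homomorphism, and let $D\in\mathcal G$ be a lift of $\Psi(\mu_0)$. Suppose that
\begin{itemize}
\item in type (D), each $\Psi(w_i)$ has a lift $D_i$ such that $D_iDD_i^{-1}$ commutes with $D$;
\item in type (S), $D^2=1$.
\end{itemize}
Then $\Psi$ lifts to a homomorphism $\pi\to\mathcal G$ that sends $\mu_0$ to $D$.
\end{lemma}

\begin{proof}
The obstruction to lifting lies in $H^2(\pi;\mathcal Z)$, which injects into $H^2(X;\mathcal Z)=\Hom(H_2(X),\mathcal Z)$. Its value on the torus $T_i$ is the commutator of any lifts of the images of the two elements in \eqref{EqTori}. In type (D) this commutator is trivial by hypothesis. In type (S) it is $c=[D,D_i]$, where $D_i$ lifts $\Psi(w_i)$. As $c$ is central, $c^2=[D^2,D_i]=1$, and so $c=1$. Hence a lift exists. Multiplying it by $g\mapsto c_0^{\eps(g)}$, for a suitable $c_0\in\mathcal Z$, makes it send $\mu_0$ to $D$.
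\end{proof}

\section{Clasp Numbers and Satellites}\label{SecProofs}

We now prove the results of the introduction, for the knot $K=K(k,s)$ and the pattern $P=P(k,s)$ with $k$ and $s$ as in \eqref{EqParameters} and \eqref{EqS}. In each proof we build an admissible representation that is nontrivial on $[\mu,a]$, in contradiction with Proposition \ref{PropForcing}. We repeatedly use the fact that restricting the two arguments of a bilinear form to subspaces of codimensions $i$ and $j$ lowers its rank by at most $i+j$.

\subsection{Proof of Theorem \ref{Main1}}

\begin{theorem}\label{ThmClasp}
The knot $K$ satisfies $g_4(K)=1$ and $\ctop(K)>b_0$.
\end{theorem}

\begin{proof}
By Proposition \ref{PropUpper} it suffices to prove the inequality, which also shows that $K$ is not slice. Suppose that $K$ bounds a disk of type (D) with $b\le b_0$.

The modules $V$ and $\Lambda\otimes V$ are good, of dimensions $2$ and $4$. By Proposition \ref{PropExtension}, the extendable cocycles $x$ have codimension at most $2\kappa$ in $Z_k$. By the same proposition and Lemma \ref{LemForm}(i), the reductions of the extendable cocycles $\xi\in Z_0(G;\Lambda\otimes V)$ have codimension at most $4\kappa$ in $Z_k$. By \eqref{EqRank} the rank of $\Omega$ exceeds $6\kappa$. So we can choose extendable $\xi$ and $x$ with
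\[
\Omega(\overline\xi,x)\ne0.
\]

Let $\mathcal G$ be the group of block upper triangular automorphisms of $\Lambda\oplus V\oplus\C$ whose first diagonal block is a power of $t$ and whose last diagonal entry is $1$. Let $\mathcal Z_2\cong\Lambda$ be the normal subgroup of matrices that differ from the identity only in the corner, and let $\mathcal Z_1=(t-1)\mathcal Z_2$. Then $\mathcal Z_1\cong\C$ is central in $\mathcal G$, and $\mathcal Z_2/\mathcal Z_1\cong\C$ is central in $\mathcal G/\mathcal Z_1$.

With its corner omitted, formula \eqref{EqTriangular} defines a homomorphism $\Psi\colon\pi\to\mathcal G/\mathcal Z_2$. Since $\xi$ and $x$ vanish on $\mu_0$ and on the $w_i$, the elements $\Psi(\mu_0)$ and $\Psi(w_i)$ have block diagonal lifts $D$ and $D_i$. The diagonal part of \eqref{EqTriangular} is a homomorphism on $\pi$, so $D$ commutes with $D_iDD_i^{-1}$. By Lemma \ref{LemLift}, $\Psi$ lifts to $\Psi_1\colon\pi\to\mathcal G/\mathcal Z_1$ with $\Psi_1(\mu_0)=D$.

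Each $\Psi_1(w_i)$ has a lift $c_iD_i$ with $c_i\in\mathcal Z_2$. The conjugate of $D$ by $c_iD_i$ differs from $D_iDD_i^{-1}$ by an element of the central subgroup $\mathcal Z_1$, so it also commutes with $D$. A second application of Lemma \ref{LemLift} gives a representation $\Phi$ of $\pi$ of the form \eqref{EqTriangular}.

This representation is good, so $\Phi([\mu,a])=1$ by Proposition \ref{PropForcing}. But $\Phi([\mu,a])\ne1$ by Lemma \ref{LemCorner}, which is a contradiction.
\end{proof}

Taking $b_0=n$ gives Theorem \ref{Main1}.

\begin{proof}[Proof of Corollary \ref{Main3}]
A path of length $\ell$ from $[K]$ to $[U]$ in $\mathcal{CK}_\times$ is a sequence of concordances and $\ell$ crossing changes. Its trace gives an immersed disk for $K$ with $\ell$ double points. So the knot of Theorem \ref{ThmClasp} is at distance greater than $b_0$ from $[U]$ in the graph, while $d_g([K],[U])=1$.
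\end{proof}

\begin{remark}
The proof does not apply to the genus one surface bounded by $K$, since the meridian in \eqref{EqTriangular} does not have order two when $\mathcal A=\Lambda$. For that surface $[\mu,a]$ is the relation imposed by a tube, and $\Omega$ is exactly what obstructs the lift.
\end{remark}

\subsection{Proof of Theorem \ref{Main2}}
In the satellite, the meridian $\mu$ of the companion equals $\mu'a'$. It can therefore act on $\Lambda$ as $t$ even when the meridian $\mu'$ of the satellite has order two. This lets us run the same argument against embedded surfaces.

\begin{theorem}\label{ThmSatellite}
The satellite $P(K)$ satisfies $2\gtop(P(K))>b_0$.
\end{theorem}

\begin{proof}
Suppose that $P(K)$ bounds a surface of type (S) with $b\le b_0$. Let $Z_k'$ and $\Omega'$ be the copies of $Z_k$ and $\Omega$ that belong to $G_k'$. A cocycle in $Z_k'$ vanishes on $\mu'a'$, and a cocycle in $Z_k$ vanishes on $\mu$. Extending by zero on the other factor, we regard both spaces as subspaces of $Z_0(G;V)$. Put $d=8\kappa+1$. By \eqref{EqParameters} and \eqref{EqRank}, both $\Omega$ and $\Omega'$ have rank greater than $8\kappa d^2+2\kappa$, and in particular greater than $d+4\kappa$.

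We shall construct a block upper triangular representation of $\pi$ on
\[
\C\oplus V\oplus\C\oplus V\oplus\C,
\]
whose summands we number $0,1,2,3,4$. Every representation below sends $\mu_0$ to a block diagonal matrix of order two, so that Lemma \ref{LemLift} is available.

\smallskip
\noindent\emph{Step 1: the summands $2,3,4$.}
By Proposition \ref{PropExtension} there are extendable cocycles $y_1,\dots,y_d$ and $x_1,\dots,x_d$ in $Z_k$ with $\Omega(y_i,x_j)=\delta_{ij}$. For each pair $(i,j)$, Lemma \ref{LemLift} supplies a corner, and hence a good module $M_{ij}=\C\oplus V\oplus\C$ of the form \eqref{EqTriangular} with cocycles $y_i$ and $x_j$. On $G_k'$ these cocycles vanish, so the corner is a homomorphism $G_k'\to\C$. It vanishes on $\mu'$ and is therefore zero. Thus $G_k'$ acts block diagonally on $M_{ij}$.

\smallskip
\noindent\emph{Step 2: the summands $1,2,3,4$.}
For $u\in Z_k'$, define $u^{ij}\in Z_0(G;\Hom(M_{ij},V))$ to be $(u,0,0)$ on $G_k'$ and zero on $G_k$. This is a cocycle by Step 1, and it depends linearly on $u$. The module $\Hom(M_{ij},V)$ is good of dimension $8$. So the $u$ for which all $d^2$ cocycles $u^{ij}$ are extendable form a subspace of codimension at most $8\kappa d^2$ in $Z_k'$. Any such $u$ is itself extendable, as one sees by restricting to the submodule $\C\subset M_{ij}$.

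By the rank estimate, we can choose such a $u$, and an extendable $u'\in Z_k'$, with
\[
\Omega'(u',u)=1.
\]
Let $\Theta_{ij}$ be the representation of $\pi$ on the summands $1,2,3,4$ given by $u^{ij}$. On the summands $1,2$ it is the extension given by $u$, and on the summands $3,4$ it is the extension given by $x_j$.

\smallskip
\noindent\emph{Step 3: the summands $0,1,2$.}
Lemma \ref{LemLift} gives a good module $M=\C\oplus V\oplus\C$ of the form \eqref{EqTriangular} with cocycles $u'$ and $u$. On $G_k$ these cocycles vanish, so the corner is a homomorphism $G_k\to\C$. By Lemma \ref{LemCorner} for $G_k'$, its value on $\mu=\mu'a'$ is $\Omega'(u',u)=1$. Therefore
\[
M\cong\Lambda\oplus V\qquad\text{as a $G_k$-module}.
\]
Here $\Lambda$ is spanned by the summands $0$ and $2$, and reduction modulo $t-1$ is the projection to the summand $2$.

\smallskip
\noindent\emph{Step 4: the summands $0,1,2,3$.}
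By Lemma \ref{LemForm}(i), each $y_i$ is the reduction of a cocycle $\xi_i\in Z^1(G_k;\Hom(V,\Lambda))$ that vanishes on $\mu$. By Step 3 we may extend $\xi_i$ by zero on $G_k'$, and regard it as an element of $Z_0(G;\Hom(V,M))$. This module is good of dimension $8$, and $d>8\kappa$. So some nonzero combination $\xi=\sum c_i\xi_i$ is extendable. It gives a representation $\Xi$ of $\pi$ on the summands $0,1,2,3$. Choose $j$ with $c_j\ne0$, so that
\[
\Omega(\overline\xi,x_j)=c_j\ne0.
\]

\smallskip
\noindent\emph{Step 5: assembling.}
For this $j$, the representations $\Theta_{1j},\dots,\Theta_{dj}$ agree on the summands $1,2$ and on the summands $3,4$. Combining their upper right blocks with coefficients $c_1,\dots,c_d$ gives another representation $\Theta$ of $\pi$ on the summands $1,2,3,4$.

We claim that $\Xi$ and $\Theta$ induce the same representation on the summands $1,2,3$. Each is given by a cocycle on $\pi$ with values in $\Hom(V,M')$, where $M'=V\oplus\C$ is the extension given by $u$. Both cocycles vanish on $G_k'$, and both equal $(0,\overline\xi)$ on $G_k$. Since $\Hom(V,M')$ is good, they are equal by Proposition \ref{PropExtension}(i).

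Let $\mathcal G$ be the group of block upper triangular automorphisms of the whole space with first and last diagonal entries $1$. Let $\mathcal Z\cong\C$ be the central subgroup given by the entry in position $(0,4)$. By the claim, $\Xi$ and $\Theta$ fit together to a homomorphism $\pi\to\mathcal G/\mathcal Z$. By Lemma \ref{LemLift} it lifts to a representation $\Phi$ of $\pi$. This representation is good, so $\Phi([\mu,a])=1$ by Proposition \ref{PropForcing}.

On $G_k$, the blocks of $\Phi$ in positions $(0,1)$, $(1,2)$, $(1,3)$ and $(1,4)$ vanish by construction, so the summand $1$ splits off. What remains is a representation of $G_k$ on $\Lambda\oplus V\oplus\C$ of the form \eqref{EqTriangular}, with cocycles $\xi$ and $x_j$. By Lemma \ref{LemCorner} it is nontrivial on $[\mu,a]$, which is a contradiction.
\end{proof}

Theorem \ref{Main2} follows from Theorem \ref{ThmSatellite} with $b_0=2n$, together with Proposition \ref{PropUpper} and Theorem \ref{ThmClasp}.

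\begin{remark}
The slicing number and the concordance unknotting number are both at least $c_4$ \cite{OS}. So Theorem \ref{Main1} shows that they too are unbounded on knots of slice genus one.
\end{remark}

Our knots have large Seifert genus, and our patterns have been designed for the purpose. The following cases are not touched by the argument.

\begin{question}
Is $c_4$ bounded on knots of Seifert genus one? Does \eqref{EqConj} hold for all cable patterns?
\end{question}

\begin{thebibliography}{FNOP25}

\bibitem[CG86]{CG} A. Casson and C. Gordon, \emph{Cobordism of classical knots}, in: \`A la recherche de la topologie perdue, Progr. Math. 62, Birkh\"auser, 1986, 181--199.

\bibitem[Cha14]{Cha} J. C. Cha, \emph{Amenable $L^2$-theoretic methods and knot concordance}, Int. Math. Res. Not. (2014), no. 17, 4768--4803.

\bibitem[CMP19]{CMP} J. C. Cha, A. N. Miller and M. Powell, \emph{Two-solvable and two-bipolar knots with large four-genera}, arXiv:1901.02060.

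\bibitem[CO12]{CO} J. C. Cha and K. Orr, \emph{$L^2$-signatures, homology localization, and amenable groups}, Comm. Pure Appl. Math. 65 (2012), 790--832.

\bibitem[ChG85]{ChG} J. Cheeger and M. Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985), 1--34.

\bibitem[CH18]{CH} T. Cochran and S. Harvey, \emph{The geometry of the knot concordance space}, Algebr. Geom. Topol. 18 (2018).

\bibitem[CHL09]{CHL} T. Cochran, S. Harvey and C. Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. 13 (2009), 1419--1482.

\bibitem[COT04]{COT} T. Cochran, K. Orr and P. Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. 79 (2004), 105--123.

\bibitem[CT07]{CT} T. Cochran and P. Teichner, \emph{Knot concordance and von Neumann $\rho$-invariants}, Duke Math. J. 137 (2007), 337--379.

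\bibitem[DS24]{DS} A. Daemi and C. Scaduto, \emph{Chern--Simons functional, singular instantons, and the 4-dimensional clasp number}, J. Eur. Math. Soc. 26 (2024).

\bibitem[FMP22]{FMP} P. Feller, A. N. Miller and J. Pinz\'on-Caicedo, \emph{The topological slice genus of satellite knots}, Algebr. Geom. Topol. 22 (2022).

\bibitem[FP22]{FP} P. Feller and J. Park, \emph{A note on the four-dimensional clasp number of knots}, Math. Proc. Cambridge Philos. Soc. 173 (2022).

\bibitem[FQ90]{FQ} M. Freedman and F. Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[FNOP25]{FNOP} S. Friedl, M. Nagel, P. Orson and M. Powell, \emph{The foundations of four-manifold theory in the topological category}, NYJM Monographs 6, 2025.

\bibitem[Gil82]{Gilmer} P. Gilmer, \emph{On the slice genus of knots}, Invent. Math. 66 (1982), 191--197.

\bibitem[HNT90]{HNT} J. Hoste, Y. Nakanishi and K. Taniyama, \emph{Unknotting operations involving trivial tangles}, Osaka J. Math. 27 (1990), 555--566.

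\bibitem[JLM19]{JLM} S. Jabuka, B. Liu and A. H. Moore, \emph{Knot graphs and Gromov hyperbolicity}, arXiv:1912.03766.

\bibitem[JZ20]{JZ} A. Juh\'asz and I. Zemke, \emph{New Heegaard Floer slice genus and clasp number bounds}, preprint, 2020.

\bibitem[KM21]{KM} P. Kronheimer and T. Mrowka, \emph{Instantons and some concordance invariants of knots}, J. London Math. Soc. 104 (2021).

\bibitem[LM85]{LM} C. Livingston and P. Melvin, \emph{Abelian invariants of satellite knots}, in: Geometry and topology, Lecture Notes in Math. 1167, Springer, 1985, 217--227.

\bibitem[MY00]{MY} H. Murakami and A. Yasuhara, \emph{Four-genus and four-dimensional clasp number of a knot}, Proc. Amer. Math. Soc. 128 (2000), 3693--3699.

\bibitem[OS16]{OS} B. Owens and S. Strle, \emph{Immersed disks, slicing numbers and concordance unknotting numbers}, Comm. Anal. Geom. 24 (2016), 1107--1138.

\bibitem[PP22]{PP} J. Park and M. Powell, \emph{A ribbon obstruction and derivatives of knots}, Israel J. Math. 250 (2022).

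\bibitem[Shi74]{Shibuya} T. Shibuya, \emph{Some relations among various numerical invariants for links}, Osaka J. Math. 11 (1974), 313--322.

\end{thebibliography}

\end{document}
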